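\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\ab}{\mathrm{ab}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\frob}{Frob}
\DeclareMathOperator{\disc}{disc}
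\DeclareMathOperator{\PSL}{PSL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\begin{document}

\title[Stability of positive rank]{Stability of positive rank for elliptic curves in a prescribed number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a number field $L$, Poonen asked whether some elliptic curve over $\QQ$ has rank one over both $\QQ$ and $L$. We answer this affirmatively for every field of prime degree, and for every $S_n$-field with $6\nmid n$. We also find curves whose positive rank is unchanged in any given Galois field of degree coprime to $3$ that does not contain $\sqrt{-3}$. The proofs are unconditional and combine descent by isogeny with Chebotarev's theorem and linear patterns in the primes. The problem for an arbitrary number field is not resolved.
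\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $L$ be a number field of degree $n\geq 2$, with normal closure $N$, and let $E$ be an elliptic curve over $\QQ$. We shall say that $E$ is {\em stable} for $L$ if
$$
\rank E(L)=\rank E(\QQ)>0.
$$
This paper is concerned with the construction of stable curves when $L$ is given in advance. Poonen \cite{poonen} proved that a stable curve of rank one gives rise to a Diophantine definition of $\ZZ$ in the ring of integers of $L$, and Shlapentokh \cite{shl} showed that any positive rank will serve. The second part of the following question was raised in \cite{poonen}.

\begin{question}\label{q:1}
Does every number field admit a stable elliptic curve? Does it admit one of rank one?
\end{question}

The second part should not be expected to have a positive answer for all fields. Every place of $\QQ$ has an even number of places above it in $\QQ(\sqrt{-1},\sqrt{17})$, so that every elliptic curve over $\QQ$ has root number $+1$ over this field, and conjecturally even rank. (Phenomena of this type are studied by Dokchitser and Dokchitser \cite{DD}.)

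Mazur and Rubin \cite{MR} obtained curves of rank one with no rank growth in a cyclic extension of prime degree, assuming the finiteness of Tate--Shafarevich groups. Koymans and Pagano \cite{KP} later found that one can dispense with such an assumption, for certain quadratic extensions, by carrying out descent in a family with a section and asking for the linear factors of its discriminant to take prime values. Arbitrary quadratic extensions were treated by Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} using abelian varieties of higher dimension, and by Zywina \cite{zywina} using elliptic curves of rank one. Quadratic extensions suffice for Hilbert's tenth problem over rings of integers, since the curve is allowed to change at each step of a tower. There is no such reduction for Question \ref{q:1}. Thus the existence of a stable curve appears as a hypothesis in recent work of Pasten and Vidaux \cite[Thm.~1.1]{PV}, where it is verified only for quadratic fields. (Bhargava and Burungale \cite{BB} have since reached the conclusion of that work by a route which avoids the hypothesis.)

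\subsection{Curves of rank one}

Our first result answers both parts of Question \ref{q:1} for three classes of fields. No restriction is placed on their ramification or signature.

\begin{thm}\label{t:1}
Let $L$ be a number field of degree $n\geq 3$. Assume that one of the following holds:
\begin{enumerate}
\item[(i)] $n$ is prime;
\item[(ii)] $\Gal(N/\QQ)\cong S_n$ and $6\nmid n$;
\item[(iii)] $n$ is odd and $L=\QQ(\sqrt[n]{a})$ for some $a\in\QQ$.
\end{enumerate}
Then there are infinitely many elliptic curves $E/\QQ$, with distinct $j$-invariants, such that
$$
\rank E(L)=\rank E(\QQ)=1.
$$
\end{thm}

Together with \cite{zywina}, which covers $n=2$, this settles Poonen's question for all fields of prime degree.

\subsection{A general criterion}

For a prime $\ell$, let $P$ be the $\FF_\ell$-vector space on the $n$ embeddings of $L$ into $\overline{\QQ}$, with its natural Galois action. Let $P_0\subset P$ be the submodule of vectors whose coordinates sum to zero.

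\begin{defin}
Let $\ell\in\{2,3\}$. We say that $L$ is {\em $\ell$-admissible} if $P$ is semisimple and if, in the case $\ell=3$, either $\sqrt{-3}\notin N$ or $P_0$ is simple of dimension at least $2$.
\end{defin}

The following is our main result, from which Theorem \ref{t:1} will be deduced.

\begin{thm}\label{t:2}
Let $L$ be a number field that is $2$-admissible or $3$-admissible. Then there are infinitely many semistable elliptic curves over $\QQ$, with distinct $j$-invariants, that are stable for $L$. If some rational prime is inert in $L$, then these curves can be taken to have rank one.
\end{thm}

Maschke's theorem yields the following consequence.

\begin{cor}\label{c:1}
Let $L/\QQ$ be a Galois extension of degree coprime to $3$, with $\sqrt{-3}\notin L$. Then $L$ admits infinitely many stable elliptic curves.
\end{cor}

In particular, this applies to every Galois $2$-extension not containing $\sqrt{-3}$, including those for which root numbers are expected to rule out rank one.

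As in \cite{KP}, we shall specialise an elliptic fibration with a section at a point where five linear forms are prime, up to fixed multipliers. Its fibres carry an isogeny of degree $\ell$, and the local points that lift along this isogeny can be read off from the degenerate fibre to which the parameter is $p$-adically close. The new primes will split completely in $N$, and we have no control over the power residue symbols between their prime ideal factors. We therefore choose the multipliers so that, before the new primes are introduced, the Selmer groups are exactly large enough to absorb them. The outcome then depends only on the Frobenius classes of the new primes in a fixed field, and these can be prescribed using work of Frei, K\"onig and Tinkov\'a \cite{FKT}. Our use of Chebotarev's theorem to shrink Selmer groups follows Mazur and Rubin \cite{MR}, while the idea of preparing a Selmer group in advance for the arrival of the new primes is due to Koymans and Pagano \cite{KP}.

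\subsection{Further questions}

Our work falls short of a complete answer to Question \ref{q:1}. It says nothing about $S_6$-sextic fields, for example, or about the Galois field $\QQ(\sqrt{-3},\sqrt[3]{2})$. Semisimplicity is used in an essential way in Lemma \ref{l:values}, and it also allows us to separate the classes of the rational points from the rest of the Selmer group. It could be ensured by taking $\ell\nmid [N:\QQ]$, but elliptic curves over $\QQ$ do not have rational isogenies of large prime degree. It would also be interesting to work over a general base field, for which one would want an analogue of Theorem \ref{t:FKT} over number fields.

\subsection{Summary of the paper}

Section \ref{s:group} contains the facts about permutation modules and cocycles that we need. In Section \ref{s:selmer} we attach Selmer groups to a pair of finite sets of primes and show how to prescribe their dimensions. The two elliptic fibrations are constructed in Section \ref{s:fibrations}, and Theorem \ref{t:2} is proved in Section \ref{s:proof}. In Section \ref{s:examples} we check admissibility for the fields in Theorem \ref{t:1}.

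\section{Group-theoretic results}\label{s:group}

Until the end of Section \ref{s:proof} we fix $\ell\in\{2,3\}$ and an $\ell$-admissible field $L$. We put
$$
F=N(\mu_{2\ell}),\quad G=\Gal(F/\QQ),\quad H=\Gal(F/L),
$$
so that $P=\FF_\ell[G/H]$. Let $S$ be the set of primes dividing $6\disc(L)$. Then $F/\QQ$ is unramified at all primes outside $S$. Dimensions are taken over $\FF_\ell$. Let $\cW$ be the set of isomorphism classes of simple constituents of $P$, which includes the trivial module $\1$. For any $\FF_\ell[G]$-module $W$ we write $W^*=\Hom(W,\mu_\ell)$.

\subsection{Permutation modules}

The $G$-invariant vectors in $P$ are the constants, and the $G$-invariant linear forms are the multiples of the coordinate sum. Since $P$ is semisimple, it follows that $\ell\nmid n$, that $P=\1\oplus P_0$, and that $\1$ does not occur in $P_0$. Furthermore, $W^*$ is non-trivial for each $W\in\cW\setminus\{\1\}$. This is clear if $\ell=2$, while for $\ell=3$ either alternative in the definition of admissibility prevents $\mu_3$ from occurring in $P$.

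For $g\in G$ we define vectors in $\ZZ^{\cW}$ by
$$
\ba_g=-\left(\dim W^{g}\right)_{W\in\cW},\qquad \bb_g=\left(\dim (W^*)^{g}\right)_{W\in\cW}.
$$
Let $\cM$ be the additive monoid that they generate, and let $\be\in\ZZ^{\cW}$ be the unit vector indexed by $\1$.

\begin{lemma}\label{l:monoid}
The monoid $\cM$ is a group. If some rational prime is inert in $L$, then $\be\in\cM$.
\end{lemma}

\begin{proof}
If $g$ acts trivially on $\mu_\ell$ then $\bb_g=-\ba_g$. This proves the first statement for $\ell=2$. If $\ell=3$ and $\sqrt{-3}\notin N$, then $G=\Gal(N/\QQ)\times\{\pm1\}$. Since $\ker(g^2-1)=\ker(g-1)\oplus\ker(g+1)$ on any $\FF_3[G]$-module, we have
$$
\ba_{(g,-1)}=\ba_{(g,1)},\qquad \bb_{(g,-1)}=\ba_{(g,1)}-\ba_{(g^2,1)}.
$$
Hence $\cM$ is the group generated by the vectors $\ba_{(g,1)}$. In the remaining case $\cW=\{\1,P_0\}$ and $n\geq 3$. Some $g\in G$ then acts trivially on $\mu_3$ but non-trivially on $G/H$, and $\ba_1,\ba_g$ are linearly independent. Thus $\cM$ contains a subgroup of finite index in $\ZZ^2$, which forces it to be a group.

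Finally, the Frobenius element $g$ of an inert prime acts transitively on $G/H$. (If the prime lies in $S$, we take any lift to $G$ of its Frobenius element in $\Gal(N/\QQ)$.) Then $P_0^g=0$ and so $\ba_g=-\be$.
\end{proof}

\begin{lemma}\label{l:cyclic}
Let $X$ be $W$ or $W^*$, for some $W\in\cW$. A class in $H^1(G,X)$ that vanishes on every cyclic subgroup of $G$ is zero.
\end{lemma}

\begin{proof}
Since $X$ is a direct summand of $P$ or $P^*$, Shapiro's lemma reduces us to the same statement for $H^1(H,\ZZ/\ell\ZZ)$ and $H^1(H,\mu_\ell)$. The subgroup $H'\subset H$ acting trivially on $\mu_\ell$ has index coprime to $\ell$. Hence both groups embed in $\Hom(H',\ZZ/\ell\ZZ)$, where the statement is obvious.
\end{proof}

\subsection{Values of cocycles}

Let $\Gamma_F=\Gal(\overline{\QQ}/F)$. If $X$ is an $\FF_\ell[G]$-module, then any $h\in H^1(\QQ,X)$ restricts to a homomorphism $\Gamma_F\to X$, which vanishes precisely when $h$ is inflated from $H^1(G,X)$.

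\begin{lemma}\label{l:values}
Let $X_1,\dots,X_m$ be pairwise non-isomorphic simple $\FF_\ell[G]$-modules, and put $k_j=\End_G(X_j)$. Let $Z_j\subset H^1(\QQ,X_j)$ be finite $k_j$-subspaces containing no non-zero inflated class. Given any $k_j$-linear maps $\lambda_j:Z_j\to X_j$, there exists $\sigma\in\Gamma_F$ such that $h(\sigma)=\lambda_j(h)$ for all $j$ and all $h\in Z_j$.
\end{lemma}

\begin{proof}
Evaluation defines a homomorphism from $\Gamma_F$ to the semisimple module $Y=\bigoplus_j\Hom_{k_j}(Z_j,X_j)$, whose image is a submodule. If it were proper, it would be killed by a non-zero $G$-homomorphism $Y\to X_j$, for some $j$. Any such map is evaluation at a non-zero element $h\in Z_j$. But then $h$ vanishes on $\Gamma_F$, contrary to hypothesis.
\end{proof}

\section{Selmer groups attached to pairs of sets of primes}\label{s:selmer}

Throughout, $A$ and $B$ will denote disjoint finite sets of primes outside $S$. For a finite $\FF_\ell[G]$-module $W$ and a place $v$ of $\QQ$, put
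$$
\cL_v(W)=
\begin{cases}
0 & \text{if $v\in A\cup\{\infty\}$,}\\
H^1(\QQ_v,W) & \text{if $v\in B$,}\\
H^1_{\mathrm{ur}}(\QQ_v,W) & \text{otherwise,}
\end{cases}
$$
where $H^1_{\mathrm{ur}}$ is the kernel of restriction to the inertia group. Let $V_W(A,B)$ be the group of classes in $H^1(\QQ,W)$ that lie in $\cL_v(W)$ for all $v$. Let $U_W(A,B)$ be the group of classes in $H^1(\QQ,W^*)$ that annihilate $\cL_v(W)$ under the local Tate pairing, for all $v$. These groups are finite, are stable under the endomorphisms of $W$, and are compatible with direct sums. We set
$$
\delta_W(A,B)=\dim V_W(A,B)-\dim U_W(A,B).
$$

The Greenberg--Wiles formula \cite[Thm.~8.7.9]{NSW} states that
$$
\delta_W(A,B)=\dim W^G-\dim (W^*)^G+\sum_v\left(\dim\cL_v(W)-\dim H^0(\QQ_v,W)\right).
$$
The unramified conditions contribute nothing to the sum. By local duality and the local Euler characteristic formula, a prime $p\in B$ contributes $\dim H^0(\QQ_p,W^*)$. Writing $c\in G$ for a complex conjugation, we deduce that
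\begin{equation}\label{eq:GW}
\left(\delta_W(A,B)\right)_{W\in\cW}=(\ell-2)\be+\ba_c+\sum_{p\in A}\ba_{\frob_p}+\sum_{p\in B}\bb_{\frob_p}.
\end{equation}

Let $Q$ be a finite set of primes outside $S\cup A\cup B$ that split completely in $F$. Evaluation at Frobenius elements gives maps
\begin{equation}\label{eq:loc}
V_W(A,B)\to W^{Q},\qquad U_W(A,B)\to (W^*)^{Q},
\end{equation}
whose kernels are $V_W(A\cup Q,B)$ and $U_W(A,B\cup Q)$, respectively.

\begin{lemma}\label{l:absorb}
Let $W\in\cW$. If the first map in \eqref{eq:loc} is surjective, then $U_W(A\cup Q,B)=U_W(A,B)$. If the second is surjective, then $V_W(A,B\cup Q)=V_W(A,B)$.
\end{lemma}

\begin{proof}
Adjoining $Q$ to $A$ lowers $\delta_W$ by $\#Q\dim W$, by \eqref{eq:GW}. If the first map is surjective, then $\dim V_W$ falls by the same amount. Hence the inclusion $U_W(A,B)\subset U_W(A\cup Q,B)$ is an equality. The second statement is proved in the same way.
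\end{proof}

We call $(A,B)$ {\em full} if every conjugacy class of $G$ is the Frobenius class both of a prime in $A$ and of a prime in $B$. The classes in $V_W(A,B)$ are locally trivial on $A$, and those in $U_W(A,B)$ are locally trivial on $B$. For a full pair and $W\in\cW$, it therefore follows from Lemma \ref{l:cyclic} that neither group contains a non-zero inflated class. Thus Lemma \ref{l:values} applies to the collection of all $V_W(A,B)$, and also to the collection of all $U_W(A,B)$.

Henceforth we put
$$
r=6-\ell.
$$
We also put $\cW'=\cW$ if some rational prime is inert in $L$, and $\cW'=\cW\setminus\{\1\}$ otherwise.

\begin{prop}\label{p:dimensions}
Let $(A,B)$ be a full pair such that
\begin{equation}\label{eq:tuned}
\delta_W(A,B)=
\begin{cases}
0 &\text{if $W\neq\1$,}\\
1-r &\text{if $W=\1$,}
\end{cases}
\end{equation}
for all $W\in\cW'$. Then, after adjoining to $A$ and $B$ suitable primes that split completely in $F$, we have
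\begin{equation}\label{eq:dimensions}
\dim U_W(A,B)=(5-r)\dim W,\quad
\dim V_W(A,B)=
\begin{cases}
r\dim W &\text{if $W\neq\1$,}\\
1 &\text{if $W=\1$,}
\end{cases}
\end{equation}
for all $W\in\cW'$.
\end{prop}

\begin{proof}
By Lemma \ref{l:values} and Chebotarev's theorem, we can find a new prime for which the maps $U_W\to W^*$ in \eqref{eq:loc} are prescribed for all $W\in\cW'$ at once. The same is true of the maps $V_W\to W$. We proceed in three stages.

First we adjoin primes to $B$, one at a time, choosing each so that $U_W\to W^*$ is non-zero whenever $U_W\neq0$. After $k$ steps, for some $k\geq r$, we have $U_W=0$ for all $W\in\cW'$. By \eqref{eq:GW} and \eqref{eq:tuned}, the dimension of $V_W$ is now $k\dim W$ if $W\neq\1$, and $k+1-r$ if $W=\1$.

Next we adjoin $k-r$ primes to $A$, choosing each so that all the maps $V_W\to W$ are surjective. This gives $V_W$ the required dimension, and $U_W$ remains zero by Lemma \ref{l:absorb}.

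Finally, we adjoin $5-r$ primes to $A$ for which all the maps $V_W\to W$ vanish. This leaves $V_W$ unchanged, and \eqref{eq:GW} shows that $\dim U_W=(5-r)\dim W$.
\end{proof}

\section{Two elliptic fibrations}\label{s:fibrations}

\subsection{A lifting criterion}

Let $E$ be an elliptic curve with a rational point $T$ of order $\ell$. Let $\phi:E\to E'=E/\langle T\rangle$ be the quotient, and let $\hat\phi$ be its dual, which has kernel $\mu_\ell$. Over a field $K$, the obstruction to lifting points along $\phi$ is the connecting map
$$
\partial_K:E'(K)\to H^1(K,\ZZ/\ell\ZZ).
$$

\begin{defin}
Suppose that $(E,T)$ is defined over $\QQ_p$. We say that it has {\em type $0$} if $E$ has good reduction and $T$ does not reduce to the origin. If $p\geq5$ and $E$ has multiplicative reduction, with minimal discriminant $\Delta$, we say that it has
\begin{itemize}
\item {\em type $+$} if $T$ reduces to the node, and either the reduction is split or $v_p(\Delta)=\ell$;
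\item {\em type $-$} if $T$ reduces to a smooth point, and either the reduction is split or $\ell=3$.
\end{itemize}
\end{defin}

The following result is standard, but we include the short proof.

\begin{lemma}\label{l:lifting}
Let $K/\QQ_p$ be a finite extension, assumed to be unramified if $(E,T)$ has type $\pm$. The image of $\partial_K$ is the unramified subgroup for type $0$, is zero for type $+$, and is the whole group for type $-$.
\end{lemma}

\begin{proof}
For type $0$, the isogeny extends to a finite \'etale morphism $\mathscr E\to\mathscr E'$ of elliptic curves over $\mathscr O_K$. Since $H^1(\mathscr O_K,\mathscr E)=0$ by Lang's theorem, the image is $H^1(\mathscr O_K,\ZZ/\ell\ZZ)$.

For split reduction of type $+$, Tate's uniformisation identifies $\phi$ with the natural map $K^\times/q^{\ell\ZZ}\to K^\times/q^{\ZZ}$, for a suitable $q$. This is surjective, and it is bijective on the points with non-singular reduction. The latter property descends through the unramified quadratic extension, and so it also holds in the non-split case. In that case $E'$ has Kodaira type $I_1$, so that all of its $K$-points have non-singular reduction.

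For split reduction of type $-$, the isogeny is the $\ell$th power map $K^\times/q^\ZZ\to K^\times/q^{\ell\ZZ}$, whose cokernel is $K^\times/K^{\times\ell}=H^1(K,\ker\phi)$. The non-split case, in which $\ell=3$, follows by restriction and corestriction in a quadratic extension.
\end{proof}

Over a number field $K$, the factorisation $\ell=\hat\phi\circ\phi$ yields
\begin{equation}\label{eq:rank}
\rank E(K)=\dim\frac{E'(K)}{\phi E(K)}+\dim\frac{E(K)}{\hat\phi E'(K)}-1-\dim\mu_\ell(K).
\end{equation}
Note that $1+\dim\mu_\ell(\QQ)=r-2$.

\begin{cor}\label{c:descent}
Let $(E,T)$ be defined over $\QQ$. Assume that it has type $+$ on $A$, type $-$ on $B$ and type $0$ at all other primes, and that $\partial_\RR=0$. Then
$$
\rank E(\QQ)\leq\dim V_\1(A,B)+\dim U_\1(A,B)-(r-2).
$$
Moreover, if $V_W(A,B)=U_W(A,B)=0$ for all $W\in\cW\setminus\{\1\}$, then $\rank E(L)=\rank E(\QQ)$.
\end{cor}

\begin{proof}
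Shapiro's lemma identifies $H^1(L,\ZZ/\ell\ZZ)$ with $H^1(\QQ,P)$, compatibly with localisation and with the unramified subgroups. By Lemma \ref{l:lifting}, it identifies the $\phi$-Selmer group over $L$ with $V_P(A,B)$. The local images attached to $\phi$ and $\hat\phi$ are exact annihilators, by Tate's local duality for abelian varieties. Hence the $\hat\phi$-Selmer group over $L$ is $U_P(A,B)$. Likewise, the two Selmer groups over $\QQ$ are $V_\1(A,B)$ and $U_\1(A,B)$, and the first statement follows from \eqref{eq:rank}.

Since $\ell\nmid n$, we have $E(L)\otimes\ZZ_\ell=(E(\QQ)\otimes\ZZ_\ell)\oplus\Lambda$, where $\Lambda$ is the kernel of the trace. Define $\Lambda'$ similarly for $E'$. The trace corresponds to corestriction, and so to the coordinate sum on $P$. Thus $\Lambda'/\phi\Lambda$ embeds in $V_{P_0}(A,B)$ and $\Lambda/\hat\phi\Lambda'$ embeds in $U_{P_0}(A,B)$. Both groups vanish under the stated hypothesis, whence $\Lambda=\ell\Lambda$ and $\Lambda=0$.
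\end{proof}

\subsection{Construction of the fibrations}

We need a fibration whose degenerate fibres lie over rational points, and which has members of type $0$ at each prime in $S$. The latter requirement makes the fibration depend on $S$.

\begin{prop}\label{p:family}
There exist pairwise non-proportional linear forms $f_1,\dots,f_5\in\ZZ[s,t]$, a finite set $S_1$ of primes outside $S$, and a family of pairs $(E_\x,T)$, defined for $\x=(s,t)$ with $f_1(\x)\cdots f_5(\x)\neq0$, having the following properties.
\begin{enumerate}
\item[(a)] For each $p\in S$ (respectively $p\in S_1$), there is a non-empty open subset of $\ZZ_p^2$ on which $(E_\x,T)$ has type $0$ (respectively type $-$).
\item[(b)] Let $p\notin S\cup S_1$. The forms are pairwise linearly independent modulo $p$. For primitive $\x\in\ZZ_p^2$, the pair $(E_\x,T)$ has type $0$ if $p\nmid f_1(\x)\cdots f_5(\x)$, and type $-$ if $p\mid f_i(\x)$ for some $i>r$. It has type $+$ if $p\mid f_i(\x)$ for some $i\leq r$, provided that $p^2\nmid f_i(\x)$ when $\ell=2$.
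\item[(c)] The forms are simultaneously positive at some point of $\RR^2$, and $\partial_\RR=0$ at every such point.
\item[(d)] Let $\x\in\ZZ^2$. Suppose that for each $i\leq r$ there is a prime $q_i$ that divides $f_i(\x)$ exactly once and divides no other $f_j(\x)$. Then $\rank E_\x(\QQ)\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
In both cases $T=(0,0)$, and $S_1$ is the set of primes outside $S$ that divide the resultant of two of the forms. The isomorphism class of $(E_\x,T)$ will be unchanged when $\x$ is scaled, and so it suffices to find open subsets of $\QQ_p^2$ in (a).

{\em The case $\ell=3$.} Here $r=3$. Let $\alpha,\beta,\gamma$ be distinct non-zero rational numbers with sum zero. Put
\begin{gather*}
f_1=t+\alpha s,\quad f_2=t+\beta s,\quad f_3=t+\gamma s,\\
f_4=s,\quad f_5=-(\alpha\beta+\beta\gamma+\gamma\alpha)t-\alpha\beta\gamma s,
\end{gather*}
and define
$$
E_\x:\quad Y^2+3tXY+f_1f_2f_3Y=X^3.
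$$
A curve $Y^2+a_1XY+a_3Y=X^3$ has discriminant $a_3^3(a_1^3-27a_3)$ and $c_4=a_1(a_1^3-24a_3)$. Thus $E_\x$ has discriminant $27(f_1f_2f_3)^3f_4^2f_5$. The forms are pairwise non-proportional, since $f_5(1,-\alpha)=-\alpha^3$, with similar formulae for $\beta$ and $\gamma$, and $f_5(0,1)=\frac12(\alpha^2+\beta^2+\gamma^2)$. They are all positive at $(s,1)$ for small $s>0$, which gives (c) since $H^1(\RR,\ZZ/3\ZZ)=0$.

We now choose $\alpha,\beta,\gamma$. For $p\in S$, take $(a_1,a_3)=(0,1)$ if $p\neq3$, and $(a_1,a_3)=(1,1)$ if $p=3$. The discriminant is a $p$-adic unit, so that this curve and all sufficiently close ones have type $0$. Take a $\QQ_p$-point $(X_0,Y_0)$ on it with $X_0Y_0\neq0$. The numbers
$$
u_p=-Y_0/X_0,\qquad v_p=X_0^2/Y_0,\qquad w_p=-a_3/X_0
$$
have sum $a_1$ and product $a_3$. By weak approximation, we may take $(\alpha,\beta,\gamma)$ close to $(u_p,v_p,w_p)-\frac{a_1}{3}(1,1,1)$ for every $p\in S$. Then $(E_\x,T)$ has type $0$ near $\x=(1,a_1/3)$. After rescaling $s$, we may assume that $\alpha,\beta,\gamma\in\ZZ$.

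Let $p\notin S$. If $p\nmid f_1f_2f_3$ and $p\mid f_4f_5$, then $c_4\equiv3a_1a_3\not\equiv0\bmod p$ and $T$ has smooth reduction, so that we have type $-$. This applies whenever $\x\equiv(0,1)\bmod p$, which completes the proof of (a). If $p\notin S\cup S_1$ divides $f_1f_2f_3$ at a primitive point, then $p\nmid t$, because $p\nmid\alpha\beta\gamma$. The reduction $Y^2+3tXY=X^3$ has a split node at $T$, and (b) follows.

The function $Y$ induces an embedding of $E_\x(\QQ)/\hat\phi E'_\x(\QQ)$ into $\QQ^\times/\QQ^{\times3}$. The curve contains the points $(0,-f_1f_2f_3)$ and $(-f_1f_2,f_1^2f_2)$. Under the hypothesis in (d), their images are independent, as one sees from the valuations at $q_1,q_2,q_3$. Thus (d) follows from \eqref{eq:rank}.

{\em The case $\ell=2$.} Here $r=4$. For distinct positive rational numbers $\alpha,\beta$, put
$$
f_1=\alpha s+t,\quad f_2=\alpha s-t,\quad f_3=\beta s+t,\quad f_4=\beta s-t,\quad f_5=s,
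$$
and define
$$
E_\x:\quad Y^2=X(X+f_1f_2)(X+f_3f_4).
$$
The discriminant is $16(\alpha^2-\beta^2)^2(f_1f_2f_3f_4)^2f_5^4$. The forms are all positive at $(1,0)$. Whenever they are all positive, the curve has real points with $X<0$. The real connecting map for $\hat\phi$ is then surjective, and so $\partial_\RR=0$ by duality. This proves (c).

Consider the curves $Y^2=X(X+a)(X+b)$. For odd $p$, they have type $0$ near $(a,b)=(1,-1)$. For $p=2$, they have type $0$ near $(a,b)=(1,16)$. Indeed, replacing $(X,Y)$ by $(4X,8Y+4X)$ gives
$$
Y^2+XY=X^3+\tfrac14(a+b-1)X^2+\tfrac1{16}abX,
$$
which has integral coefficients and discriminant $225$ at $(1,16)$. For each $p\in S$, take a non-torsion $\QQ_p$-point $(X_0,Y_0)$ on the curve just specified that is divisible by $2$. Then
$$
X_0=t_p^2,\qquad X_0+a=\alpha_p^2,\qquad X_0+b=\beta_p^2,
$$
with $t_p,\alpha_p,\beta_p\in\QQ_p$. If $(\alpha,\beta)$ is close to $(\alpha_p,\beta_p)$ for all $p\in S$, then $(E_\x,T)$ has type $0$ near $\x=(1,t_p)$. We again rescale $s$ so that $\alpha,\beta\in\ZZ$.

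Let $p\notin S$. If $p\mid s$ and $p\nmid t$, the reduction is $Y^2=X(X-t^2)^2$, which has a split node away from $T$. This gives type $-$ and completes the proof of (a). Next, suppose that $p\notin S\cup S_1$, so that $p\nmid\alpha^2-\beta^2$. If $p$ divides one of $f_1,\dots,f_4$ exactly once at a primitive point, then the reduction has a node at $T$ and the discriminant has valuation $2$. This gives (b).

Finally, $X$ induces an embedding of $E_\x(\QQ)/\hat\phi E'_\x(\QQ)$ into $\QQ^\times/\QQ^{\times2}$. The points
$$
(-f_1f_2,0),\qquad(-f_3f_4,0),\qquad\left(f_1f_3,(\alpha+\beta)f_1f_3f_5\right)
$$
have independent images under the hypothesis in (d), and we conclude by \eqref{eq:rank}.
\end{proof}

\section{Stable curves via linear patterns in the primes}\label{s:proof}

We fix a family as in Proposition \ref{p:family}. Our goal in this section is the following result.

\begin{prop}\label{p:main}
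There exist finite sets $A,B$ with the following property. For any $z>0$, there is a point $\x\in\ZZ^2$ and distinct primes $q_1,\dots,q_5>z$, lying outside $S\cup A\cup B$, such that $q_i$ divides $f_i(\x)$ exactly once and divides no other $f_j(\x)$. Moreover, with
$$
A'=A\cup\{q_1,\dots,q_r\},\qquad B'=B\cup\{q_{r+1},\dots,q_5\},
$$
the following hold:
\begin{enumerate}
\item[(a)] $(E_\x,T)$ has type $+$ on $A'$, type $-$ on $B'$ and type $0$ elsewhere, and $\partial_\RR=0$;
\item[(b)] $V_W(A',B')=U_W(A',B')=0$ for all $W\in\cW\setminus\{\1\}$;
\item[(c)] if $\1\in\cW'$, then $V_\1(A',B')=0$ and $\dim U_\1(A',B')=r-1$.
\end{enumerate}
\end{prop}

Let us first see how this implies our main result.

\begin{proof}[Proof of Theorem \ref{t:2}]
Take $E=E_\x$, with $\x$ as in Proposition \ref{p:main}. Then $\rank E(\QQ)\geq1$ by Proposition \ref{p:family}(d), and $\rank E(L)=\rank E(\QQ)$ by Corollary \ref{c:descent}. If some prime is inert in $L$, the same corollary gives $\rank E(\QQ)\leq1$. The curve is semistable and $q_1$ divides the denominator of its $j$-invariant. Since $z$ is arbitrary, infinitely many $j$-invariants occur.
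\end{proof}

\subsection{Linear forms in Chebotarev primes}

Our analytic input is the following consequence of the asymptotic formula of Frei, K\"onig and Tinkov\'a \cite[Thm.~1.4]{FKT}, which extends the theorem of Green, Tao and Ziegler \cite{GT,GTZ}. The hypotheses ensure that all the local densities are positive. We write $M^{\ab}$ for the largest subfield of a number field $M$ that is abelian over $\QQ$.

\begin{thm}\label{t:FKT}
Let $M/\QQ$ be a finite Galois extension, let $\sigma_1,\dots,\sigma_m\in\Gal(M/\QQ)$, and let $D$ be such that $M^{\ab}\subset\QQ(\mu_D)$. Let $\psi_1,\dots,\psi_m:\ZZ^2\to\ZZ$ be affine-linear forms whose linear parts are pairwise linearly independent and are simultaneously positive at some point. Assume that
\begin{enumerate}
\item[(i)] $\psi_1\cdots\psi_m$ has no fixed prime divisor;
\item[(ii)] there exists $\y_0\in\ZZ^2$ such that each $\psi_i(\y_0)$ lies in $(\ZZ/D\ZZ)^\times=\Gal(\QQ(\mu_D)/\QQ)$ and acts on $M^{\ab}$ as $\sigma_i$ does.
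\end{enumerate}
Then, for large $R$, there are $\gg R^2/(\log R)^m$ points $\y\in\ZZ^2$ with $|\y|\leq R$ such that each $\psi_i(\y)$ is a prime whose Frobenius class in $\Gal(M/\QQ)$ contains $\sigma_i$.
\end{thm}

On discarding $O(R)$ points, we may suppose that these primes are distinct and exceed any given bound.

\subsection{Preliminary steps}

By a {\em configuration} we shall mean a pair $(A,B)$ with $S_1\subset B$, together with points $\x_p\in\ZZ_p^2$ for all $p$ in
$$
\Sigma=S\cup A\cup B,
$$
such that $(E_\x,T)$ has type $0$, $+$ or $-$ throughout a neighbourhood of $\x_p$, according as $p$ lies in $S$, $A$ or $B$. For $1\leq i\leq5$, we put
\begin{equation}\label{eq:multipliers}
m_i=\prod_{p\in\Sigma}p^{v_p(f_i(\x_p))},\qquad
u_i=\left(\frac{f_i(\x_p)}{m_i}\right)_{p\in\Sigma}\in\prod_{p\in\Sigma}\ZZ_p^\times.
\end{equation}
By means of the cyclotomic character, $u_i$ acts on every abelian extension of $\QQ$ that is unramified at the primes outside $\Sigma$. We call the configuration {\em balanced} if every $u_i$ acts trivially on $F^{\ab}$. This is what will allow the primes $q_i$ to split completely in $F$.

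Given $p\notin\Sigma$, an index $i$ and an integer $e\geq1$, we may {\em attach $p$ to $f_i$ with exponent $e$}. By this we mean that we choose a primitive $\x_p$ with $v_p(f_i(\x_p))=e$, and adjoin $p$ to $A$ if $i\leq r$ and to $B$ if $i>r$. When $\ell=2$ and $i\leq r$ we insist that $e=1$. By Proposition \ref{p:family}(b), this produces a new configuration. It multiplies $m_i$ by $p^e$ and leaves the other $m_j$ alone. Since $F$ is unramified at the primes outside $S$, the action of $u_i$ on $F^{\ab}$ is multiplied by $\frob_p^{-e}$, while that of each other $u_j$ is unchanged.

\begin{lemma}\label{l:configuration}
There exists a balanced configuration for which $(A,B)$ is full and satisfies \eqref{eq:dimensions} for all $W\in\cW'$.
\end{lemma}

\begin{proof}
Proposition \ref{p:family}(a) provides a configuration with $A=\emptyset$ and $B=S_1$. By Chebotarev's theorem, we can attach primes with exponent $1$ until $(A,B)$ is full. On attaching one further prime with exponent $1$ to each of the five forms, we can then make the configuration balanced.

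We claim that any generator of $\cM$ can be added to the vector \eqref{eq:GW} without disturbing the balance. To add $\bb_g$, attach a prime with Frobenius $g$ to $f_5$, with exponent $\#G$. When $\ell=3$ we add $\ba_g$ in the same way, using $f_1$. When $\ell=2$ we instead attach two primes with Frobenius elements $g$ and $g^{-1}$ to $f_1$, each with exponent $1$, and then add $\bb_g$. The net effect is to add $\ba_g+\ba_{g^{-1}}+\bb_g=\ba_g$, which proves the claim.

By \eqref{eq:GW}, the vector $(\delta_W)_{W\in\cW}$ lies in $\cM+\ZZ\be$. Lemma \ref{l:monoid} therefore allows us to arrange that \eqref{eq:tuned} holds for all $W\in\cW'$. Finally, we attach the primes supplied by Proposition \ref{p:dimensions}, with exponent $1$. They split completely in $F$, and so the configuration remains balanced.
\end{proof}

\subsection{Choice of the Frobenius classes}

Fix a configuration as in Lemma \ref{l:configuration}, and write $V_W=V_W(A,B)$ and $U_W=U_W(A,B)$. Let $M/F$ be the extension cut out by the restrictions to $\Gamma_F$ of all the classes in $V_W$ and $U_W$, for $W\in\cW'$. It is Galois over $\QQ$ and unramified at the primes outside $\Sigma$. The group $\cG=\Gal(M/F)$ embeds in a direct sum of simple $\FF_\ell[G]$-modules. Hence
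$$
\cG=\cG_0\oplus\cG_1,
$$
where $G$ acts trivially on $\cG_0$, and $\cG_1$ has no trivial constituent.

Let $M_0$ be the abelian extension of $\QQ$ cut out by those of our classes whose coefficient module is trivial. Then $\cG_1=\Gal(M/FM_0)$. Since $\cG_1$ has no non-zero coinvariants, it lies in the commutator subgroup of $\Gal(M/\QQ)$. It follows that $M^{\ab}=(FM_0)^{\ab}=F^{\ab}M_0$, and that restriction induces an isomorphism
\begin{equation}\label{eq:abelian}
\cG_0\cong\Gal(M^{\ab}/F^{\ab}).
\end{equation}

\begin{lemma}\label{l:frobenius}
After multiplying at most two of the points $\x_p$, with $p\in A\cup B$, by $p$-adic units, there exist $\sigma_1,\dots,\sigma_5\in\cG$ with the following properties. Each $\sigma_i$ acts on $M^{\ab}$ as $u_i$ does. For every $W\in\cW'$, the map
\begin{equation}\label{eq:V}
V_W\to W^r,\qquad h\mapsto(h(\sigma_1),\dots,h(\sigma_r))
\end{equation}
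is injective, and the map
\begin{equation}\label{eq:U}
U_W\to(W^*)^{5-r},\qquad h\mapsto(h(\sigma_{r+1}),\dots,h(\sigma_5))
\end{equation}
is surjective.
\end{lemma}

\begin{proof}
We begin with the classes whose coefficient module is trivial. These only occur when $\1\in\cW'$. They make up the line $V_\1$ and, if $\ell=2$, the line $U_\1$.

A generator $\chi$ of $V_\1$ is a non-trivial Dirichlet character that is unramified at all primes outside $B$. It must therefore ramify at some $p\in B$. Multiplying $\x_p$ by a unit multiplies the $p$-component of each $u_i$ by this unit, and so we can arrange that $\chi$ is non-trivial on $u_1$. When $\ell=2$, a generator $\eta$ of $U_\1\subset\QQ^\times/\QQ^{\times2}$ has even valuation at every prime outside $A$. It is not the class of $-1$, since $\sqrt{-1}\in F$ and $U_\1$ contains no non-zero inflated class. Thus $\eta$ ramifies at some $p'\in A$, and by scaling $\x_{p'}$ we can make $\eta$ non-trivial on $u_5$. This has no effect on $\chi$, which is unramified at $p'$. We still have a balanced configuration, because scaling preserves the isomorphism class of $(E_\x,T)$ and $F$ is unramified at $p$ and $p'$.

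By balance and \eqref{eq:abelian}, we may now define the $\cG_0$-component of $\sigma_i$ to be the element acting on $M^{\ab}$ as $u_i$. Whatever the $\cG_1$-components may be, we have $\chi(\sigma_1)\neq0$ and $\eta(\sigma_5)\neq0$ whenever these classes are present. This deals with \eqref{eq:V} for $W=\1$, and with \eqref{eq:U} when $W^*$ is trivial.

All the remaining classes vanish on $\cG_0$. By \eqref{eq:dimensions}, there are $\End_G(W)$-linear isomorphisms $V_W\to W^r$ for $W\neq\1$. Lemma \ref{l:values} allows us to choose the $\cG_1$-components of $\sigma_1,\dots,\sigma_r$ so that these isomorphisms are the maps \eqref{eq:V}. In the same way, we choose the $\cG_1$-components of $\sigma_{r+1},\dots,\sigma_5$ so that \eqref{eq:U} is an isomorphism whenever $W^*$ is non-trivial. (Each $\sigma_i$ is subject to conditions from only one of the two collections, and so an isomorphism between some $W_1$ and some $W_2^*$ causes no difficulty.)
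\end{proof}

\subsection{Completion of the proof of Proposition \ref{p:main}}

Let $D=\prod_{p\in\Sigma}p^k$, with $k$ large enough that $M^{\ab}\subset\QQ(\mu_D)$. Let $C$ be a power of $D$, and choose $\x_0\in\ZZ^2$ with $\x_0\equiv\x_p\bmod C\ZZ_p^2$ for all $p\in\Sigma$. We take $C$ so large that $Dm_i\mid C$ for each $i$, and that $(E_\x,T)$ has the prescribed type at each $p\in\Sigma$ whenever $\x\equiv\x_0\bmod C$. Define
$$
\psi_i(\y)=\frac{f_i(\x_0+C\y)}{m_i},
$$
for $1\leq i\leq5$. By \eqref{eq:multipliers}, these forms have integer coefficients and satisfy $\psi_i(\y)\equiv u_i\bmod D$ for all $\y\in\ZZ^2$.

Thus condition (ii) of Theorem \ref{t:FKT} holds for the elements $\sigma_i$ in Lemma \ref{l:frobenius}, and no prime of $\Sigma$ is a fixed divisor. Nor is any prime $p\notin\Sigma$, since $p\geq5$ and five non-zero linear forms cannot cover the $p+1$ points of $\mathbb P^1(\FF_p)$ with their zeros. The positivity condition holds by Proposition \ref{p:family}(c). We therefore obtain $\x\equiv\x_0\bmod C$ such that
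$$
f_i(\x)=m_iq_i,
$$
for distinct primes $q_i>z$ outside $\Sigma$, where $q_i$ has Frobenius $\sigma_i$ in $M$. In particular, each $q_i$ splits completely in $F$. The point $\x$ is primitive at every prime outside $\Sigma$, because the $q_i$ are distinct. Part (a) now follows from parts (b) and (c) of Proposition \ref{p:family}.

Let $W\in\cW'$. Since \eqref{eq:U} is surjective, Lemma \ref{l:absorb} gives $V_W(A,B')=V_W$. Hence $V_W(A',B')$ is the kernel of \eqref{eq:V}, which is zero. On the other hand, it follows from \eqref{eq:GW} and \eqref{eq:dimensions} that
$$
\delta_W(A',B')=\delta_W(A,B)+(5-2r)\dim W=
\begin{cases}
0&\text{if $W\neq\1$,}\\
1-r&\text{if $W=\1$.}
\end{cases}
$$
This determines the dimension of $U_W(A',B')$ and establishes (b) and (c). \qed

\section{Examples: fields of prime degree}\label{s:examples}

It remains to prove Theorem \ref{t:1}. We now write $G=\Gal(N/\QQ)$, which we regard as a transitive group on the set $\Omega$ of embeddings of $L$. We denote the standard basis of $P$ by $(e_\omega)_{\omega\in\Omega}$. If $\ell\nmid n$ then $P=\1\oplus P_0$, so that $P$ is semisimple as soon as $P_0$ is simple. If, in addition, $G$ is doubly transitive, then $P_0$ is generated by any one vector $e_\omega-e_{\omega'}$ with $\omega\neq\omega'$. To prove that $P_0$ is simple, it is then enough to find such a vector in every submodule on which $G$ acts non-trivially. The assertions of simplicity below are known (see Mortimer \cite{mortimer}), and we give the arguments for the reader's convenience.

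\begin{lemma}\label{l:examples}
Let $\ell\in\{2,3\}$ with $\ell\nmid n$.
\begin{enumerate}
\item[(a)] If $G$ has a regular abelian normal subgroup, then $P$ is semisimple.
\item[(b)] If $G=S_n$, or if $G=A_n$ with $\ell=2$ and $n\geq5$, then $P_0$ is simple.
\item[(c)] Suppose that $\Omega=\mathbb P^{d-1}(\FF_q)$ and $G\supset\PSL_d(q)$, where $\ell\nmid q$ and either $d\geq3$ or $q$ is even. Then $P_0$ is simple.
\item[(d)] If $n=11$ and $\ell=2$, or if $G=M_{23}$, $n=23$ and $\ell=3$, then $P_0$ is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the restriction of $P$ to the normal subgroup $J$ is semisimple and multiplicity-free. Thus any $G$-submodule has a unique $J$-stable complement, which is necessarily $G$-stable.

For (b), let $v\in P$ be non-constant. A suitable transposition $g$ makes $v-gv$ a non-zero multiple of some $e_\omega-e_{\omega'}$. When $\ell=2$, the same is achieved by a $3$-cycle on three coordinates that are not all equal.

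In (c), let $J$ be the group of elations whose axis is a hyperplane $\Pi$. It has order $q^{d-1}$, fixes $\Pi$ pointwise and acts regularly on $\Omega\setminus\Pi$. Let $P_J$ be the space of vectors in $P_0$ that are supported on $\Omega\setminus\Pi$. Over $\overline{\FF}_\ell$ it is the sum of the non-trivial characters of $J$, each taken once. Our hypothesis on $d$ and $q$ ensures that the stabiliser of $\Pi$ in $\PSL_d(q)$ permutes these characters transitively, and so $P_J$ is a simple module for this stabiliser. The elations generate $\PSL_d(q)$, which is doubly transitive. Hence, given a non-zero submodule of $P_0$, some $J$ acts non-trivially on it. The submodule then meets $P_J$ non-trivially and so contains it. In particular, it contains a vector $e_\omega-e_{\omega'}$.

Turning to (d), the first case holds because $G$ contains an $11$-cycle and $2$ is a primitive root modulo $11$. In the second case, $3$ has order $11$ modulo $23$. A non-zero proper submodule of $P_0$ would therefore be a faithful representation of $M_{23}$ of dimension $11$. But $M_{23}$ has a subgroup $2^4{:}A_7$, in which the $15$ non-trivial characters of $2^4$ are permuted transitively. Hence any faithful representation in characteristic $3$ has dimension at least $15$.
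\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
By Theorem \ref{t:2} and Chebotarev's theorem, it suffices to show that $G$ contains an $n$-cycle and that $L$ is $\ell$-admissible for some $\ell\in\{2,3\}$.

In case (ii) we apply Lemma \ref{l:examples}(b), with $\ell=2$ if $n$ is odd and $\ell=3$ otherwise.

In case (iii) the polynomial $X^n-a$ is irreducible. For any prime $p\mid n$, the field $\QQ(\sqrt[p]{a})$ has degree $p$ and is not Galois, so that $a$ is not a $p$th power in $\QQ(\mu_n)$. As $n$ is odd, $X^n-a$ remains irreducible over $\QQ(\mu_n)$. Thus $\Gal(N/\QQ(\mu_n))$ is a regular cyclic normal subgroup of $G$, and Lemma \ref{l:examples}(a) applies with $\ell=2$.

In case (i) any element of order $n$ is an $n$-cycle. By Burnside's theorem and the classification of finite simple groups (see \cite[\S3.5 and \S7.7]{DM}), a transitive group of odd prime degree $n$ is one of the following:
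\begin{itemize}
\item a subgroup of $\mathrm{AGL}_1(\FF_n)$ containing the translations;
\item $A_n$ or $S_n$, with $n\geq5$;
\item a group between $\PSL_d(q)$ and $\mathrm{P}\Gamma\mathrm{L}_d(q)$, acting on the points of a projective space, with $n=(q^d-1)/(q-1)$;
\item $\PSL_2(11)$ or $M_{11}$ with $n=11$, or $M_{23}$ with $n=23$.
\end{itemize}
The first two families, and the groups of degree $11$, are covered by Lemma \ref{l:examples} with $\ell=2$. This includes all groups of degree $3$, so that we may assume $n\geq5$. In the third family, if $q$ is odd then $d\geq3$, since $n$ is odd, and we use part (c) with $\ell=2$. If $q$ is even we use part (c) with $\ell=3$. For $M_{23}$ we use part (d) with $\ell=3$. Whenever we have taken $\ell=3$, the module $P_0$ is simple of dimension at least $2$. Hence $L$ is admissible in every case.
\end{proof}

\end{document}
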